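# Asymptotic Stability of Undular Bores for Perturbations with Algebraic Decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** When dissipation is weak, the traveling wave of the Korteweg–de Vries–Burgers equation is an undular bore with a long train of large oscillations. This wave is shown to be spectrally and asymptotically stable for all sufficiently small values of the viscosity. A small perturbation with algebraic spatial decay of any order decays in time at the rates that Engler obtained for monotone profiles. Stability was previously known only for a bounded range of the ratio of dispersion to dissipation. The proof uses quadratic invariants of the Korteweg–de Vries equation to show that a solution of the eigenvalue equation that decays at $+\infty$ has no zeros. It is not computer assisted.

## 1. Introduction

This paper concerns traveling waves of

$$u_t+u_{xxx}-\alpha u_{xx}+g(u)_x=0,\qquad \alpha>0, \tag{1.1}$$

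in coordinates in which the wave $\phi$ is at rest. The main case is the Korteweg–de Vries–Burgers equation. After a Galilean transformation and a rescaling, it has $g(u)=(u^2-1)/2$ and $\phi(\mp\infty)=\pm1$. The only remaining parameter is $\alpha$, or equivalently the relative dispersion $\nu=\alpha^{-2}$.

For each $\alpha$ there is a profile, unique up to translation, and it is monotone exactly when $\nu\le 1/4$ [3]. As $\alpha\to0$ it develops on the order of $1/\alpha$ large oscillations. These range from solitary waves at the front, through cnoidal waves, to small sinusoidal waves at the rear. A formal modulation theory for this limit was given in [1] and [9].

Pego [16] proved the stability of monotone profiles. For such profiles and convex $g$, Engler [8, Theorem 4.2] showed, sharpening [14], that spatial decay of order $k>1$ of the integrated perturbation yields temporal decay $t^{m-k}$ in a norm with weight of order $m$. His argument interpolates between an unweighted and an exponentially weighted energy estimate, both of which use the sign of $\phi'$.

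Profiles close to the monotone range were treated in [12] and [13]. More recently, Barker, Bronski, Hur and Yang [2], partly with validated numerics, and Chen, Eun, Kang and Shen [6] obtained stability under large perturbations. Decay rates in that setting are given in [19], and monotone profiles for cubic and quartic fluxes are studied in [7]. Together the results for the quadratic flux cover $\nu\le3.9$; see the survey in [5]. For higher powers in the flux, the computations of Pego, Smereka and Weinstein [17] show that weakly damped profiles can be unstable.

The main result here, Theorem 4.1, is that *the Korteweg–de Vries–Burgers profile is asymptotically stable for all sufficiently large $\nu$, with the rates $t^{m-k}$ for all $0\le m\le k$.* The perturbation must be small, but only in an unweighted norm. The threshold for $\nu$ is not computed, and the bounded interval between $3.9$ and this threshold remains open.

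Howard and Zumbrun [10] showed that spectral stability of such waves implies nonlinear stability. The essential new step is therefore the proof of spectral stability. It draws on two ideas from the theory of cnoidal waves: squared eigenfunctions of the Lax pair solve the linearized equation [4], and higher conserved quantities can be combined to obtain a definite sign [15]. A related singular limit for periodic waves is analyzed in [11]. All identities needed below are verified directly.

Section 2 contains a version of Engler's interpolation principle. Section 3 derives the decay rates from a spectral condition, and Section 4 proves this condition for small $\alpha$. The appendices contain the linear estimates, the identities for the eigenvalue equation, two estimates for the profile, and an inequality for elliptic functions.

The norms of $(1+|x|)^kf$ and $e^{\rho|x|}f$ in $L^p(\mathbb R)$ are written $\|f\|_{p,k}$ and $\|f\|_{p,\rho}$, and the corresponding spaces $L^{p,k}$ and $L^{p,\rho}$. The letter $\rho$ always indicates an exponential weight. Positive constants $C,c$ may change from line to line. In Section 4 and Appendices B and C they are independent of $\alpha$.

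## 2. An Interpolation Lemma

The following variant of [8, Theorem 2.1] includes the endpoint cases.

**Lemma 2.1.** *Let $2\le p\le\infty$, $t\ge1$ and $\rho,\gamma>0$. Let $T$ be a linear operator with*

$$\|Tf\|_p\le C_0\|f\|_2,\qquad \|Tf\|_{p,\rho}\le C_0e^{-\gamma t}\|f\|_{2,\rho}.$$

*Then $\|Tf\|_{p,m}\le Ct^{m-k}\|f\|_{2,k}$ for $0\le m\le k$, with $C$ independent of $t$.*

*Proof.* For $m=0$, split $f$ at $|x|=\gamma t/(2\rho)$. Apply the first bound to the outer part and the second to the inner part.

For $m>0$, let $A_i=\{2^i\le1+|x|<2^{i+1}\}$ and $d_i=2^i+t$. The $L^2\to L^p$ norm of $1_{A_i}T1_{A_l}$ is at most

$$C_0\min\big(1,e^{\rho2^{l+1}-\rho2^i-\gamma t}\big)\le C\min\big(1,(2^l/d_i)^{k+1}\big).$$

After multiplication by $t^{k-m}2^{im-lk}$, this is at most

$$C(2^i/d_i)^m\min\big((d_i/2^l)^k,\,2^l/d_i\big).$$

This matrix has uniformly bounded row and column sums. Schur's test and the inclusion $\ell^2\subset\ell^p$ finish the proof. ∎

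## 3. Generalized Korteweg–de Vries–Burgers Equations

Let $g\in C^2$ have bounded second derivative, with $g(\phi_\pm)=0$ and $g'(\phi_-)>0>g'(\phi_+)$. Let $\phi$ solve

$$\phi''-\alpha\phi'+g(\phi)=0,\qquad \phi(\pm\infty)=\phi_\pm .$$

Both rest points are hyperbolic, so the limits are approached exponentially. Set $L=\partial_x^3-\alpha\partial_x^2+g'(\phi)\partial_x$. The spectral condition is:

**(S)** *For $\operatorname{Re}\lambda\ge0$, the equation $Lv+\lambda v=0$ has no nonzero solution that decays exponentially at both ends.*

If $g$ is convex and $\phi$ is decreasing, (S) follows from

$$\operatorname{Re}\lambda\,\|v\|_2^2+\alpha\|v'\|_2^2=\tfrac12\int g''(\phi)\phi'|v|^2 .$$

As usual, the profile is shifted so that the perturbation has mass zero, and the initial value is written $u(\cdot,0)=\phi+\Psi'$.

**Theorem 3.1.** *Assume (S). There is $\delta>0$ such that the solution of (1.1) exists for all $t>0$ whenever $\|\Psi\|_{H^1}\le\delta$. For $2\le p\le\infty$ it satisfies $\|u(\cdot,t)-\phi\|_p\to0$. If also $\Psi\in L^{2,k}$ and $0\le m\le k$, then*

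$$\|u(\cdot,t)-\phi\|_{p,m}\le C_{k,m}\,t^{m-k}\|\Psi\|_{2,k}\qquad(t\ge1). \tag{3.1}$$

Compared with [8, Theorem 4.2], this asks for one derivative of $\Psi$. It does not require monotonicity, $k>1$, or smallness of the weighted norm.

*Proof.* **Step 0.** With $u=\phi+v_x$, the problem becomes

$$v_t+Lv=\mathcal N(v):=g(\phi)+g'(\phi)v_x-g(\phi+v_x),\qquad v(0)=\Psi .$$

**Step 1.** Let $\|v\|_Y=\sup_t\|v\|_{H^1}+\|v_x\|_{L^2(0,\infty;H^1)}$. This norm controls $v_x$ in $L^2_tL^\infty_x$, $L^2_tL^2_x$ and $L^\infty_tL^2_x$. Hence

$$\|\mathcal N(v)-\mathcal N(\tilde v)\|_{L^1_tL^2_x\cap L^2_tL^2_x}\le C(\|v\|_Y+\|\tilde v\|_Y)\|v-\tilde v\|_Y .$$

By (A.5) and the contraction principle, there is a global solution with $\|v\|_Y\le C\delta$.

**Step 2.** Write $\mathcal N(v)=av_x$ with $|a|\le C|v_x|$. Regard $a$ as given, and let $T(t)$ be the solution operator of the linear equation $h_t+Lh=ah_x$ from time $0$. Then $v(t)=T(t)\Psi$. Since $\|a\|_{L^2_tL^\infty_x}\le C\delta$, the term $ah_x$ can be absorbed in both versions of (A.4). For small $\delta$ this gives

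$$\|T(t)f\|_2\le C\|f\|_2,\qquad \|T(t)f\|_{2,\rho}\le Ce^{-\gamma t}\|f\|_{2,\rho}.$$

**Step 3.** Since $a\in L^\infty_tL^2_x$, we have $\|(a-g'(\phi))h_x\|_2\le C(\|h_x\|_2+\|h_x\|_\infty)$. Iterating Duhamel's formula on $[t-1,t]$ with (A.1) yields

$$\|h_x(t)\|_2+\|h_x(t)\|_\infty\le C\|h(t-1)\|_2,$$

and the same holds with the weight $e^{\rho|x|}$. Lemma 2.1 therefore applies to $\partial_xT(t)$ and gives (3.1). Convergence for $\Psi$ without additional decay follows because $L^{2,1}$ is dense in $L^2$. ∎

## 4. Undular Bores

From now on $g(u)=(u^2-1)/2$ and $\phi_\pm=\mp1$. Put

$$\psi=\phi',\qquad \chi=\tfrac12(1-\phi^2),\qquad P(z)=z^3-3z,\qquad H=3\psi^2+P(\phi).$$

Then $\psi'=\chi+\alpha\psi$ and $H'=6\alpha\psi^2$. Thus $H$ increases from $-2$ to $2$, and $-1<\phi<2$. Translate so that $x=0$ is the last zero of $\phi$.

For $-2<H<2$, let $z_1<z_2<z_3$ be the roots of $P(z)=H$, and let

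$$r^2=\frac{z_3-z_2}{z_3-z_1}.$$

Then $z_2\le\phi\le z_3$, and $r\in(0,1)$ is the modulus of the cnoidal wave with energy $H$. We have $r\to0$ as $H\to-2$, and $1-r^2\ge c\sqrt{2-H}$.

**Theorem 4.1.** *There is $\alpha_0>0$ such that the Korteweg–de Vries–Burgers profile satisfies (S) for every $0<\alpha\le\alpha_0$. Consequently, for each such $\alpha$ there is $\delta>0$ with the following property. If $u(\cdot,0)=\phi+\Psi'$ and $\|\Psi\|_{H^1}\le\delta$, then $u$ exists for all time, converges to $\phi$ in $L^2\cap L^\infty$, and satisfies*

$$\|u(\cdot,t)-\phi\|_{p,m}\le C_{\alpha,k,m}\,t^{m-k}\|\Psi\|_{2,k}\qquad(t\ge1,\ \ 0\le m\le k,\ \ 2\le p\le\infty).$$

*Proof.* By Theorem 3.1 it suffices to prove (S). Steps 0 and 1 reduce this to showing that one particular solution has no zeros when $\lambda$ is imaginary. Step 2 gives a criterion for that. Steps 3–5 follow the solution from the front of the bore to its rear.

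**Step 0. The Evans function.** The eigenvalue equation is

$$v'''-\alpha v''+\phi v'+\lambda v=0. \tag{4.1}$$

The limiting characteristic equations are $\mu^3-\alpha\mu^2+\phi_\pm\mu+\lambda=0$. For $\operatorname{Re}\lambda\ge0$, $\lambda\ne0$, they have no imaginary root. By continuation from large $\lambda>0$, each has one root $\mu_\pm$ with negative real part and two roots with positive real part. At $\lambda=0$, $\mu_\pm$ remains simple and is the only root of least real part.

We use the standard Volterra construction for exponentially convergent coefficients (see [18]). It gives a solution $v_+(x,\lambda)$, analytic in $\lambda$ up to the imaginary axis, such that

$$\lim_{x\to\infty}e^{-\mu_+x}v_+=1,\qquad \lim_{x\to-\infty}e^{-\mu_-x}v_+=:E(\lambda),$$

locally uniformly in $\lambda$. Condition (S) fails at $\lambda$ exactly when $E(\lambda)=0$.

**Step 1. Reduction to imaginary $\lambda$.** For $\lambda=0$, $v_+$ is a multiple of $1+\phi$. It has no zeros, and $E(0)\ne0$.

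The same is true for $|\lambda|\ge R$, where $R$ is independent of $\alpha\le1$. To see this, rescale $x$ by $|\lambda|^{1/3}$. Then (4.1) becomes an $O(|\lambda|^{-1/3})$ perturbation of $v'''+(\lambda/|\lambda|)v=0$. This equation has one exponent with real part at most $-\sqrt3/2$ and two with nonnegative real part. In the corresponding diagonal coordinates, $v=c_1+c_2+c_3$. The cone $|c_2|^2+|c_3|^2\le|c_1|^2/9$ contains $v_+$ near $+\infty$ and is invariant for decreasing $x$. In this cone $v\ne0$, and $|c_1|$ grows as $x$ decreases.

The remaining steps prove the following statement.

> **Claim.** If $\alpha$ is small and $0<\omega\le R$, then $v_+(\cdot,i\omega)$ has no real zeros, and $E(i\omega)\ne0$.

The Claim implies (S). Indeed, by conjugation, $v_+(x,\cdot)$ then has no zeros on the boundary of the half disc $\{\operatorname{Re}\lambda>0,\ |\lambda|<R\}$, for any $x$. The number of zeros inside is therefore independent of $x$, and it is zero for large $x$. Let $x\to-\infty$. Since $E\not\equiv0$, Hurwitz's theorem shows that $E$ has no zeros inside the half disc.

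**Step 2. A criterion for $v\neq0$.** Fix $\lambda=i\omega$ with $0<\omega\le R$, and write $v=v_+$. Set

$$w=v',\qquad p=w'-\alpha w,\qquad y=\frac{\chi w-\psi p}{\lambda},\qquad U=(v,w,p,y).$$

Let $z>1$ be the largest real root of $P(z)=H+27\omega^2$, and let $n=z-\phi>0$. Define

$$Q=|v|^2+\frac2\omega\operatorname{Im}\bar wp,\qquad \Lambda=3p-y-nv+\frac{3(\psi+3\lambda)}{n}\,w,$$

$$\ell=\frac{\Lambda}{\sqrt{P'(z)}},\qquad \sigma=\frac{n}{\sqrt{P'(z)}},\qquad q=\frac{|\ell|}{\sqrt Q}.$$

For $\alpha=0$, both $Q$ and $|\Lambda|$ would be constant. For $\alpha>0$, (B.2) gives

$$Q'=\alpha(Q-|v|^2),\qquad\text{so that}\qquad Q(x)=\alpha\int_x^\infty e^{\alpha(x-s)}|v(s)|^2\,ds>0. \tag{4.2}$$

By Lemma B.1, $\sigma^2\le\max(r^2,1/3)$, and

$$|v|\ge\sqrt Q\,\Big(\sqrt{(1-\sigma^2)(1-q^2)}-\sigma q\Big)>0\qquad\text{if } q^2+\sigma^2<1. \tag{4.3}$$

The task is thus to keep $q$ small enough.

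Let $\kappa$ be the function in Lemma D.1, regarded as a function of $H$. Choose $H_3$ so close to $-2$ that, for $H\le H_3$, we have $\kappa=1/4$ and $r^2<1/100$, and Lemma B.4 applies. With $C_*$ from that lemma, choose $H_2\in(-2,H_3)$ such that

$$\log\frac{H_3+2}{H_2+2}>16\,C_*. \tag{4.4}$$

A level $H_1$ close to $2$ will be chosen in Step 3. Define $x_i$ by $H(x_i)=H_i$. For small $\alpha$ we then have $x_2<x_3<x_1<0$.

**Step 3. The front.** On $x\ge0$ we have $\phi'<0$ by Lemma C.1. Suppose that $v(x)=0$ at some $x\ge0$. Multiplying (4.1) by $\bar v$ and integrating gives

$$\tfrac12|v'(x)|^2+\alpha\int_x^\infty|v'|^2-\tfrac12\int_x^\infty\phi'|v|^2=0,$$

which is impossible.

Let $V(x)=\|v\|_{L^2(x,x+1)}$. The coefficients of (4.1) are uniformly bounded, so $|v|+|w|+|p|\le CV$ on $\mathbb R$. Lemma B.1 then gives

$$|U|\le C(|\Lambda|+V),\qquad \big||\Lambda|'\big|\le C\alpha(|\Lambda|+V)\qquad(x\ge x_2). \tag{4.5}$$

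On $x\ge0$, the Volterra construction is uniform in $\alpha$ and $\omega$. Indeed, $0<1+\phi\le e^{-x/2}$ there. Moreover, even at $\alpha=0$ the polynomial $\mu^3-\mu+i\omega$ has one root in each open half plane and one on the imaginary axis. Hence $V(x)\le Ce^{-cx}V(0)$ for $x\ge0$.

By (C.1) and (C.2), $\alpha|x_2|\le C$. Apply Gronwall's inequality to (4.5), starting from $+\infty$. The result is

$$|\Lambda(x)|\le C\alpha\Big(V(0)+\int_x^0V\Big)\qquad(x_2\le x\le0). \tag{4.6}$$

On the same interval, (4.2) gives

$$\alpha\sup_{[x,0]}V^2+\alpha\int_x^0V^2\le CQ(x). \tag{4.7}$$

Thus $q^2\le C\alpha(1+|x|)$. By (C.1), $q^2\le C(2-H)^{3/4}$ wherever $x\le0$ and $H\ge1$.

Since $1-r^2\ge c\sqrt{2-H}$, we can fix $H_1<2$ such that

$$q^2\le\tfrac12(1-r^2)<\kappa\quad\text{and}\quad r^2\ge\tfrac13\qquad\text{on }[x_1,0].$$

By (4.3), $v$ has no zeros in $[x_1,\infty)$.

**Step 4. The cnoidal region.** We show that

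$$v\ne0\ \text{ on }[x_2,x_1],\qquad |v|^2\ge Q/2\ \text{ on }[x_2,x_3]. \tag{4.8}$$

*Low frequencies.* Let $\omega\le\omega_1$, with $\omega_1$ small. Starting from $x_1$, Lemma B.2 gives $q^2\le\kappa$ at a sequence of points that crosses $[x_2,x_1]$ in steps of bounded length. Between these points, (4.2), (4.5) and (4.7) give $q\le\sqrt\kappa+C\sqrt\alpha$.

On this interval $\sigma^2\le r^2+o(1)$ as $\omega\to0$, and $\kappa\le\frac34(1-r^2)$. So $q^2+\sigma^2<1$ if $\omega_1$ and $\alpha$ are small. On $[x_2,x_3]$ we may assume $q^2\le0.26$ and $\sigma^2\le0.01$. Now (4.3) implies (4.8). Fix such an $\omega_1$.

*Other frequencies.* Let $\omega_1\le\omega\le R$. By (4.3) and the bound on $\sigma$, it suffices to show that $\sup_{[x_2,0]}q\to0$ as $\alpha\to0$, uniformly in $\omega$. By compactness, we may assume that $\omega\to\omega_*>0$ as $\alpha\to0$.

Let $\Sigma$, $a_0$ and $Z$ be as in Lemma B.3, and let $\varepsilon>0$. By (C.1) and (C.2), there is a smooth function $\zeta(H)$ with values in $[0,1]$ and compact support in $(-2,2)\setminus\Sigma$ such that, for small $\alpha$,

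$$\alpha\,\big|\{x\in[x_2,0]:\zeta(H(x))\ne1\}\big|\le\varepsilon .$$

In the notation of Appendix B, the corrected form $\hat\Lambda=\Lambda-\alpha\zeta Z$ satisfies

$$\hat\Lambda'=\frac{3i\omega}{n}\hat\Lambda+\alpha\zeta a_0\Lambda+\alpha(1-\zeta)X_1\Lambda-\alpha^2X_1(\zeta Z).$$

For small $\alpha$, (4.5) gives $|U|\le C(|\hat\Lambda|+V)$. Therefore

$$\big||\hat\Lambda|'\big|\le C\alpha|\hat\Lambda|+C\alpha(1-\zeta+C_\varepsilon\alpha)V,$$

where $C$ is independent of $\varepsilon$. Use Gronwall's inequality with (4.6) at $x=0$, and then the Cauchy–Schwarz inequality with (4.7). This gives $q\le C\sqrt\varepsilon+C_\varepsilon\sqrt\alpha$ on $[x_2,0]$, and proves (4.8).

**Step 5. The rear.** Let $F$ be the form in Lemma B.4. By (4.2) and (4.8), $e^{-\alpha x/2}Q$ is nonincreasing on $[x_2,x_3]$. If $F(x_2)\ge0$, Lemma B.4 gives

$$C_*Q(x_3)\ge F(x_3)\ge\frac\alpha4\int_{x_2}^{x_3}e^{\alpha(x_3-x)/2}|v|^2\,dx\ge\frac\alpha8(x_3-x_2)Q(x_3).$$

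But $H'\le2\alpha(H+2)$, so (4.4) implies $\alpha(x_3-x_2)>8C_*$. Hence $F(x_2)<0$.

Since $e^{-\alpha x/2}F$ is increasing for $x\le x_3$, it stays below a negative constant on $(-\infty,x_2]$. Lemma B.4 then shows that $v\ne0$ there.

Finally, let $\mu=s+i\tau$ with $0<s\le\alpha/3$. Then

$$\operatorname{Re}(\mu^3-\alpha\mu^2+\mu)=s(s^2-\alpha s+1)+(\alpha-3s)\tau^2>0.$$

So the two decaying modes at $-\infty$ have $\operatorname{Re}\mu>\alpha/3$. If $E(i\omega)=0$, then $U=O(e^{\alpha x/3})$ and $e^{-\alpha x/2}F\to0$ as $x\to-\infty$, a contradiction. This proves the Claim and the theorem. ∎

## Appendix A: Linearization about a Spectrally Stable Profile

Assume the hypotheses of Theorem 3.1, and let $\rho>0$ be small. For $L_0=\partial_x^3-\alpha\partial_x^2$, the Fourier transform gives

$$\|\partial_x^je^{-tL_0}f\|_2\le Ct^{-j/2}\|f\|_2\quad(j=0,1,2),\qquad \|\partial_xe^{-tL_0}f\|_\infty\le Ct^{-3/4}\|f\|_2 \tag{A.1}$$

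for $0<t\le1$. Conjugation by $e^{\pm\rho x}$ gives the same bounds with the weight $e^{\rho|x|}$. By Duhamel's formula, they persist when a first order term with bounded Lipschitz coefficient is added.

Let $b$ be an affine function of a translate of $\tanh$, with $b(\pm\infty)=g'(\phi_\pm)$ and $b(0)=0$. Put $L_b=L_0+b\partial_x$ and $W=\cosh2\rho x$. If $h_t+L_bh=f$, then

$$\frac d{dt}\int Wh^2+\int(2\alpha W+3W')h_x^2=\int\big(W'''+\alpha W''+(bW)'\big)h^2+2\int Whf .$$

The coefficient of $h^2$ on the right is at most $W(b'+2\rho b\tanh2\rho x+4\alpha\rho^2+8\rho^3)$. As in [8, Appendix B], the bracket is uniformly negative for small $\rho$. To see this, choose $M$ with $M|b(\pm M)|>2\alpha$. Use the first term for $|x|\le M$ and the second for $|x|\ge M$. Thus

$$\frac d{dt}\int Wh^2+\alpha\int Wh_x^2+\gamma_0\int Wh^2\le2\int Whf \tag{A.2}$$

for some $\gamma_0>0$. The inequality also holds with $W=1$ and $\gamma_0=0$.

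The function $d=g'(\phi)-b$ decays exponentially. By smoothing and Rellich's theorem, the operator

$$e^{-tL}-e^{-tL_b}=-\int_0^te^{-(t-s)L}\,d\,\partial_xe^{-sL_b}\,ds$$

is compact on $L^{2,\rho}$. So $e^{-tL}$ has essential spectral radius less than one. If its growth bound were nonnegative, $-L$ would have an eigenvalue with $\operatorname{Re}\lambda\ge0$ and an eigenfunction in $L^{2,\rho}$. This contradicts (S). Hence, for some $0<\gamma<\gamma_0/4$,

$$\|e^{-tL}f\|_{2,\rho}\le Ce^{-2\gamma t}\|f\|_{2,\rho}. \tag{A.3}$$

It follows that solutions of $h_t+Lh=f$ satisfy

$$\|e^{\gamma t}h\|_{L^\infty_tL^{2,\rho}}+\|e^{\gamma t}h_x\|_{L^2_tL^{2,\rho}}\le C\big(\|h(0)\|_{2,\rho}+\|e^{\gamma t}f\|_{L^1_tL^{2,\rho}}\big), \tag{A.4}$$

*and also the same estimate with $\rho=\gamma=0$.*

For the proof, write $h=h_1+h_2$, where $h_{1,t}+L_bh_1=f$ and $h_1(0)=h(0)$. Both estimates hold for $h_1$ by (A.2). The remainder solves $h_{2,t}+Lh_2=-d\,h_{1,x}$ with $h_2(0)=0$. Because $d$ decays exponentially, this forcing lies in $L^2_tL^{2,\rho}$ even in the unweighted case. By (A.3) and Young's inequality, so does $h_2$. Now (A.2), applied to $h_2$ with forcing $-d(h_{1,x}+h_{2,x})$, bounds $h_2$ in $L^\infty_tL^{2,\rho}$ and $h_{2,x}$ in $L^2_tL^{2,\rho}$. In the weighted case the factor $e^{\gamma t}$ is carried through each step.

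Finally, testing the equation with $-h_{xx}$ gives

$$\frac d{dt}\|h_x\|_2^2+\alpha\|h_{xx}\|_2^2\le C(\|h_x\|_2^2+\|f\|_2^2).$$

Together with the unweighted version of (A.4), this yields

$$\|h\|_Y\le C\big(\|h(0)\|_{H^1}+\|f\|_{L^1_tL^2_x\cap L^2_tL^2_x}\big). \tag{A.5}$$

## Appendix B: Identities for the Eigenvalue Equation

The notation is that of Section 4, with $\lambda=i\omega$. On functions of $(\phi,\psi,U)$, differentiation in $x$ is $X_0+\alpha X_1$, where

$$\begin{aligned}X_0(\phi,\psi,v,w,p,y)&=(\psi,\ \chi,\ w,\ p,\ -\phi w-\lambda v,\ \psi v),\\ X_1(\phi,\psi,v,w,p,y)&=(0,\ \psi,\ 0,\ w,\ 0,\ y).\end{aligned}$$

Both vector fields preserve the constraint $\lambda y=\chi w-\psi p$, which is imposed throughout. Keeping $y$ as a variable makes the limit $\omega\to0$ regular.

Put $j=\omega^{-1}\operatorname{Im}\bar wp$. Then

$$\psi j=-\operatorname{Re}\bar wy,\qquad \chi j=-\operatorname{Re}\bar py,\qquad X_0j=-\operatorname{Re}\bar vw,\qquad X_1j=j. \tag{B.1}$$

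Since $Q=|v|^2+2j$,

$$X_0Q=0,\qquad X_1Q=Q-|v|^2. \tag{B.2}$$

The equation for $z$ reads

$$3(\psi^2+9\omega^2)=nN,\qquad N:=n^2+3n\phi-6\chi=P'(z)-3zn+n^2. \tag{B.3}$$

Note also that $2(N+3\chi)=P'(z)-n^2$. Define

$$\theta=\frac w{\psi-3\lambda},\qquad \xi=v+n\theta,\qquad \eta=\sqrt{P'(z)}\,\theta,\qquad\text{so that}\quad v=\xi-\sigma\eta .$$

**Lemma B.1.** *We have*

$$X_0\Lambda=\frac{3\lambda}n\Lambda,\qquad Q=|\xi|^2+|\ell|^2-|\eta-\ell|^2. \tag{B.4}$$

*Moreover, $\sigma^2\le\max(r^2,1/3)$, and (4.3) holds. Uniformly for $H\ge H_2>-2$ and $0<\omega\le R$,*

$$|y|\le|\Lambda|+C(|v|+|w|+|p|),\qquad \big||\Lambda|'\big|\le C\alpha|U| .$$

*Proof.* Since $X_0n=-\psi$,

$$X_0\Lambda=-3\lambda v+\frac{3(\psi+3\lambda)}np+\Big(-3\phi-n+\frac{3\chi}n+\frac{3\psi(\psi+3\lambda)}{n^2}\Big)w .$$

Subtract $3\lambda\Lambda/n$ and use the constraint. What remains is $n^{-2}\big(3(\psi^2+9\omega^2)-nN\big)w=0$. Next,

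$$\operatorname{Re}\bar\theta\Lambda=j-n\operatorname{Re}\bar\theta v+(N+3\chi)|\theta|^2 .$$

Thus $Q=|v+n\theta|^2-P'(z)|\theta|^2+2\operatorname{Re}\bar\theta\Lambda$, which proves (B.4).

We have $\sigma^2\le(z-z_2)^2/(3z^2-3)$. The right side equals $r^2$ at $z=z_3$ and tends to $1/3$ as $z\to\infty$. Its derivative has the sign of $zz_2-1$, so it has no interior maximum. This proves the bound on $\sigma$.

By (B.4) and the Cauchy–Schwarz inequality,

$$|\xi|\ge\sqrt{(1-\sigma^2)(1-q^2)Q}+\sigma|\eta-\ell| .$$

Inserting this into $v=\xi-\sigma(\eta-\ell)-\sigma\ell$ gives (4.3).

The last two bounds are immediate where $n$ is bounded away from zero. Elsewhere, (B.3) shows that $N$ is bounded away from zero. The constraint and (B.3) give

$$\frac{\psi-3\lambda}{\psi+3\lambda}\,\Lambda=-3p-y+\frac{3(\psi-3\lambda)}N\big((n+3\phi)w-(\psi-3\lambda)v\big). \tag{B.5}$$

The right side has the same modulus as $\Lambda$, and its coefficients are smooth up to $\omega=0$. ∎

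Let $T(H)$ be the period of the closed $X_0$-orbit with energy $H$ in the $(\phi,\psi)$ plane.

**Lemma B.2.** *Let $-2<H_2<H_1<2$ and $G=|\ell|^2-\kappa Q$, with $\kappa$ from Lemma D.1. Let $\alpha$ and $\omega$ be sufficiently small, with no restriction on their ratio. If $H(x)\in[H_2,H_1]$ and $G(x)\le0$, then $G\big(x-T(H(x))\big)\le0$.*

*Proof.* In this region $(\psi,\chi)\ne0$. The constraint therefore defines a smooth vector bundle of rank three, including at $\omega=0$. By (B.1) and (B.5), $G$ is a smooth Hermitian form on this bundle, and $X_0G=0$. We compute the average $\langle X_1G\rangle$ over one period of the $X_0$-flow at $\omega=0$.

At $\omega=0$ we have $z=z_3$, $(w,p)=\theta(\psi,\chi)$, and

$$\Lambda=-y-nv+\tfrac12(P'(z)-n^2)\theta .$$

The quantities $\ell,\xi,\eta$ are coordinates on the fibre and are constant along the flow. Since $X_1\theta=0$ and $X_1n=X_1z=6\psi^2/P'(z)$,

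$$X_1\Lambda=\Lambda+(n-X_1z)\xi-\big(\tfrac12(P'(z)+n^2)-3zX_1z\big)\theta .$$

Put $h=z_3-z_1$. The cnoidal wave is given by $n=hr^2S$ with $S=\operatorname{sn}^2$, and

$$P'(z)=h^2r^2,\qquad 3z=h(1+r^2),\qquad \sigma=rS,\qquad 3\psi^2=h^3r^4S(1-S)(1-r^2S).$$

From $dz_i/dH=1/P'(z_i)$ one finds

$$\frac{d(r^2)}{dH}=\frac{2(1-r^2+r^4)}{h^3r^2(1-r^2)} .$$

Use the notation $b,B,D,d,\dot\kappa$ of Appendix D, and put $e=2(1+r^2)D$. Then $\langle X_1\kappa\rangle=-\dot\kappa$, and

$$\begin{aligned}\langle X_1\ell\rangle&=(1-e)\ell+(b-2rD)(\xi-\eta)-(B/2-d)\eta,\\ \langle X_1Q\rangle&=Q-\langle|\xi-\sigma\eta|^2\rangle=bQ+2(1-b)\operatorname{Re}\bar\ell\eta-b|\xi-\eta|^2-B|\eta|^2 .\end{aligned}$$

Consequently

$$\begin{aligned}\langle X_1G\rangle+(\dot\kappa/\kappa-b)G={}&(2-2e-b+\dot\kappa/\kappa)|\ell|^2+\kappa b|\xi-\eta|^2+\kappa B|\eta|^2\\&+2\operatorname{Re}\bar\ell\,\big[(b-2rD)(\xi-\eta)-(B/2-d+\kappa(1-b))\eta\big].\end{aligned}$$

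This form is positive definite if

$$\dot\kappa+\kappa(2-2e-b)>\frac{(b-2rD)^2}b+\frac{(B/2-d+\kappa(1-b))^2}B .$$

Since $(1-b)^2\le B\le1-b$, the last term is at most $(B/2-d)^2/B+\kappa(1-b-2d)+\kappa^2$. Since $e-d=2rD$, the inequality follows from (D.1).

By compactness, positivity persists for small $\omega$ and $\alpha$ when the average is taken along the flow of $X_0+\alpha X_1$ over $[x-T,x]$. Therefore

$$G(x-T)=G(x)-\alpha\int_{x-T}^xX_1G\le\big(1+\alpha T(\dot\kappa/\kappa-b)\big)G(x)\le0 .\qquad∎$$

**Lemma B.3.** *There is a function $a_0(\phi,\psi,\omega)$, continuous for $\phi\ge-1$, $H\le2$, $\omega>0$, with the following property. For each $\omega_*>0$ there is a set $\Sigma\subset(-2,2)$, without accumulation points in $(-2,2)$, such that*

$$X_1\Lambda=a_0\Lambda+(X_0-3\lambda/n)Z .$$

*Here $Z$ is a linear form in $U$. Its coefficients are defined and smooth for $(H,\omega)$ in a neighborhood of $\big((-2,2)\setminus\Sigma\big)\times\{\omega_*\}$.*

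*Proof.* For $\omega>0$ the form $Q$ is nondegenerate, so $\xi,\eta,\ell$ are coordinates. By (B.4), the plane $\{\ell=0\}$ is invariant under $X_0$. So is its $Q$-orthogonal complement, the line $\{\xi=0,\ \eta=\ell\}$. Choose $a_0$ so that $X_1\Lambda-a_0\Lambda$ vanishes on this line, and seek $Z$ vanishing on it too.

Along each closed orbit, this is a linear periodic differential equation for $Z$. Let $M$ be the monodromy on $\{\ell=0\}$. There is a unique periodic solution, smooth in the parameters, provided

$$\Delta(H,\omega):=\det\big(M-e^{i\Theta}\big)\ne0,\qquad \Theta=\int_0^{T(H)}\frac{3\omega}n\,dx .$$

The function $\Delta(\cdot,\omega_*)$ is real analytic on $(-2,2)$. Let $\Sigma$ be its zero set. It remains to show that it does not vanish identically.

As $H\to-2$, we have $T\to2\pi$ and $\phi\to1$. The three Floquet multipliers tend to $e^{2\pi i\tau_l}$, where $\tau_l^3-\tau_l=\omega_*$. Let $\tau_3>1$ be the positive root. Then $z\to3\tau_3^2-2$, and so $\Theta\to2\pi\tau_3$.

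The other two roots are either nonreal or lie in $(-1,0)$. In the latter case $(\tau_3-\tau_1)^2=4-3\tau_2^2\in(1,4)$, and likewise with $\tau_1$ and $\tau_2$ exchanged. Thus neither $\tau_3-\tau_1$ nor $\tau_3-\tau_2$ is an integer, and $\Delta$ has a nonzero limit. ∎

**Lemma B.4.** *There is a Hermitian form $F$ in $U$ with the following properties for $0<\omega\le R$ and small $\alpha$.*

1. *Along $v_+$, $F\le C_*Q$ on $\mathbb R$, where $C_*$ depends only on $R$.*
2. *If $H$ is sufficiently close to $-2$, independently of $\alpha$ and $\omega$, then $|F|\le C|U|^2$ and $F'-\frac\alpha2F\ge\frac\alpha4|U|^2$. In the same region, $v=0$ implies $F\ge0$.*

*Proof.* Set $F=F_0+\alpha K$, where $K=9\operatorname{Re}\bar wp-3\operatorname{Re}\bar vw$ and

$$\begin{aligned}F_0={}&9|p|^2+|y|^2+6(\phi+1)|w|^2+(\phi^2-4\phi)|v|^2+(6\phi-12)\operatorname{Re}\bar vp\\&-6\psi\operatorname{Re}\bar vw+(4-2\phi)\operatorname{Re}\bar vy+18\omega\operatorname{Im}\bar vw-(\phi-1)(\phi-3)j .\end{aligned}$$

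Then $X_0F_0=0$. To check this, use (B.1) and $X_0\operatorname{Re}\bar vy=\psi(|v|^2-j)$. The coefficient of $\operatorname{Re}\bar wp$ is $-18\phi+12(\phi+1)+6\phi-12=0$. The coefficient of $\operatorname{Re}\bar vw$ is

$$2(\phi^2-4\phi)-\phi(6\phi-12)-6\chi+(\phi-1)(\phi-3)=0 .$$

All other terms cancel in pairs.

The last three terms of $F_0$ are fixed by $X_1$, and $X_1|y|^2=2|y|^2$. Hence $F_0-X_1F_0\le C(|v|^2+|w|^2+|p|^2)\le CV^2$. It follows from (4.2) that

$$F_0(x)=\alpha\int_x^\infty e^{\alpha(x-s)}(F_0-X_1F_0)\,ds\le CQ(x).$$

Also $\alpha|K|\le C\alpha V^2\le CQ$. This proves the first statement.

By (B.1), the last term of $F_0$ equals $\frac{2(3-\phi)}{1+\phi}\operatorname{Re}\bar py$. Thus $F$ has smooth bounded coefficients near $(\phi,\psi)=(1,0)$. At that point,

$$X_1F_0-\tfrac12F_0+X_0K=\tfrac32|v|^2+6|w|^2+\tfrac92|p|^2+\tfrac32|y|^2+\operatorname{Re}\bar y(v+p)\ge\tfrac12|U|^2 .$$

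If also $v=0$, then $F_0=9|p|^2+|y|^2+12|w|^2+2\operatorname{Re}\bar py$, which is positive definite in $(w,p,y)$. The second statement follows by continuity. ∎

## Appendix C: Estimates for the Profile

**Lemma C.1.** *Let $\alpha$ be small. On $x\ge0$ we have $\phi'<0$, $0<1+\phi\le e^{-x/2}$ and $H\ge2-C\alpha$. Moreover,*

$$\alpha(1+|x|)\le C(2-H(x))^{3/4}\qquad\text{if }x\le0\text{ and }H(x)\ge1. \tag{C.1}$$

*For intervals $I$ in a fixed compact subset of $(-2,2)$,*

$$\alpha\,\big|\{x:H(x)\in I\}\big|\le C(|I|+\alpha). \tag{C.2}$$

*Proof.* Where $\phi\le0$, the function $f=1+\phi$ satisfies $f''-\alpha f'\ge f/2$. So all its critical points there are strict minima, which gives $\phi'<0$ on $x\ge0$. Hence $2-H(0)=6\alpha\int_0^\infty\psi^2\le C\alpha$. On any interval $[a,b]$ where $\phi\le0$, the maximum principle gives

$$f(x)\le e^{-(x-a)/2}+e^{-(b-x)/2}. \tag{C.3}$$

Taking $a=0$ and $b\to\infty$ proves the exponential bound.

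Let $0=s_0>s_1>\cdots$ be the zeros of $\phi$ at which $H\ge1$. At these points $\psi^2\ge1/3$, and $\psi'$ is bounded. Thus $2-H(s_i)\ge c(i+1)\alpha$.

Consider an interval in $\{H\ge1\}$ with right endpoint $s_i$ and no interior zero of $\phi$.

- If $\phi>0$ on it, its length is bounded. Indeed, $\psi^2\ge1/3$ where $0\le\phi\le3/2$, and $\psi'\le-1/2$ where $\phi\ge3/2$.
- If $\phi<0$ on it and its length is $l$, use $2-H\le2-P(\phi)\le3f^2$ and (C.3) at the midpoint. This gives $2-H(s_i)\le12e^{-l/2}$.

In both cases the length is at most $C((i+1)\alpha)^{-1/4}$. For $x$ in such an interval, summation gives

$$\alpha(1+|x|)\le C((i+1)\alpha)^{3/4}\le C(2-H(x))^{3/4}.$$

Finally, if $H(x)$ lies in a compact subset of $(-2,2)$, then $|\psi(x)|+|\psi'(x)|\ge c$. Since $\psi''$ is bounded, $H(x+1)-H(x)\ge c\alpha$. This proves (C.2). ∎

## Appendix D: An Inequality for Elliptic Averages

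Let $S=\operatorname{sn}^2(\cdot,r)$, $0<r<1$, and let $\langle\cdot\rangle$ be the mean over a period. Equivalently, $S=\sin^2\varphi$ on $(0,\pi/2)$, with probability density proportional to $(1-r^2\sin^2\varphi)^{-1/2}$. Put

$$s=\langle S\rangle,\qquad b=rs,\qquad B=\langle(1-rS)^2\rangle,$$

$$D=\langle S(1-S)(1-r^2S)\rangle,\qquad d=2(1-r+r^2)D .$$

For a function $\kappa$ of $r$, write

$$\dot\kappa=-\frac{4r^2(1-r^2+r^4)D}{1-r^2}\,\frac{d\kappa}{d(r^2)} .$$

**Lemma D.1.** *There is a smooth function $\kappa$ on $(0,1)$ with $0<\kappa\le\frac34(1-r^2)$, with equality near $r=1$ and with $\kappa=\frac14$ near $r=0$, such that*

$$\dot\kappa+\kappa(1-\kappa-4rD)>\frac{(b-2rD)^2}b+\frac{(B/2-d)^2}B . \tag{D.1}$$

*Proof.* Call the two terms on the right $J_1$ and $J_2$, and put $t=\sqrt{1-r^2}$. We first show that

$$\tfrac12\le s\le\frac1{1+t},\qquad \frac t8\le D\le\frac{1-r^2/2}8,\qquad 4D\le B\le1-r+\tfrac38r^2 . \tag{D.2}$$

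The density increases with $S$. Comparison with the uniform density therefore gives the lower bound for $s$ and the upper bound for $B$.

Let $K$ be the complete elliptic integral. The identity $\operatorname{dn}(x)\operatorname{dn}(x+K)=t$ gives $1-r^2s=\langle\operatorname{dn}^2\rangle\ge t$, which is the upper bound for $s$. It also gives $\pi/(2K)=\langle\operatorname{dn}\rangle\ge\sqrt t$. Jensen's inequality gives $\pi/(2K)\le\sqrt{1-r^2/2}$. Symmetrizing under $\varphi\mapsto\pi/2-\varphi$ shows that

$$\frac\pi{16}\sqrt t\le KD=\int_0^{\pi/2}\sin^2\varphi\cos^2\varphi\sqrt{1-r^2\sin^2\varphi}\,d\varphi\le\frac\pi{16}\sqrt{1-r^2/2}.$$

The bounds for $D$ follow.

From $S'^2=4S(1-S)(1-r^2S)$ and $\langle S''\rangle=\langle(S^2)''\rangle=0$, we get

$$B=\tfrac23\big(1+(1-3r+r^2)s\big),\qquad 15r^2D=1+r^2-2(1-r^2+r^4)s .$$

So $B-4D$ is an affine function of $s$. At $s=\frac12$ it equals $(7-15r+9r^2)/15>0$. At $s=1$ it is at least $\frac23(1-r)-\frac4{15}(1-r^2)>0$. This completes the proof of (D.2). In particular, $d\le B/2$.

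Now take $\kappa=\frac34(1-r^2)$. By (D.2),

$$\dot\kappa\ge\frac{3r^2(1-r^2+r^4)}{8t},\qquad 4rD\le\frac r2-\frac{r^3}4\le0.28 .$$

Note that $J_1/r=(s-2D)^2/s$ is convex in $(s,D)$, increasing in $s$, and decreasing in $D$. Its value at $s=\frac58$, $2D=\frac3{20}$ is $0.361$.

*Case $r\le4/5$.* Chord bounds in the variable $r^2$ give

$$t\ge1-\tfrac58r^2,\qquad s\le\tfrac12+\tfrac{25}{128}r^2,\qquad 2D\ge\tfrac14-\tfrac5{32}r^2 .$$

By convexity, $J_1\le\frac18r+\frac38r^3$. Also $d\ge\frac14(1-r+r^2)(1-\frac58r^2)\ge B/4$, so $J_2\le B/16$. From $1/t\ge1+r^2/2$ we get $16\dot\kappa\ge6r^2-3r^4+3r^6$.

Sixteen times the difference of the two sides of (D.1) is therefore at least

$$\begin{aligned}&6r^2-3r^4+3r^6+3(1-r^2)(1-2r+3r^2+r^3)-(2r+6r^3)-\big(1-r+\tfrac38r^2\big)\\&\qquad=2-7r+\tfrac{93}8r^2+3r^3(1-r^2+r^3)-12r^4\\&\qquad\ge2-7r+11.6r^2-7.1r^3 .\end{aligned}$$

The last step uses $r^2-r^3\le4/27$ and $r\le4/5$. The cubic is decreasing and equals $0.1888$ at $r=4/5$.

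*Case $r\ge4/5$, that is, $t\le3/5$.* Here $s\le1-\frac58t$ and $2D\ge t/4$. By convexity,

$$J_1\le r(1-t)\le(1-t^2/2)(1-t).$$

Since $B\le0.44$ and $d\ge t/5$, we have $J_2\le\frac12(B/2-d)\le0.11-0.1t$. Moreover,

$$\kappa(1-\kappa-4rD)\ge\frac{t^2}3,\qquad \dot\kappa\ge\frac3{8t}-\frac{3t}4+\frac{t^3}2 .$$

Using $t^2\ge t-\frac14$, the difference of the two sides of (D.1) is at least

$$\frac3{8t}+0.35t+\frac56t^2-1.11\ge\frac3{8t}+1.18t-1.32\ge2\sqrt{0.4425}-1.32>0 .$$

It remains to modify $\kappa$ near $r=0$. As $r\to0$, the right side of (D.1) tends to $1/16$. So for small $r$, (D.1) holds whenever $\frac14\le\kappa\le\frac34$ and $|\dot\kappa|\le\frac1{16}$. For such $r$ we have $|\dot\kappa|\le C|d\kappa/d\log r|$. A cutoff that varies slowly enough in $\log r$ therefore joins $\frac34(1-r^2)$ to the constant $\frac14$ while preserving (D.1). ∎
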